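# The multiplicity formula for unitary groups over function fields. The tempered spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Arthur's multiplicity formula for the tempered cuspidal spectrum of unitary groups over function fields of large characteristic, with arbitrary ramification. The trace of a Hecke operator is computed by inserting a theta series in the trace formula. The Jacquet–Rallis fundamental lemma then takes the place of the weighted fundamental lemma and of the stabilization.

## 1. Introduction

**1.1.** We determine which tempered representations of a unitary group over a function field are automorphic. The answer is the multiplicity formula predicted by the theory of endoscopy.

Over number fields this formula is due to Mok [Mo] and to Kaletha–Mínguez–Shin–White [KMSW] (see also [AGIKMS]). It is one of the applications for which Chaudouard and Laumon [CL] proved the weighted fundamental lemma, recently extended to all groups by Halleck-Dubé [HD]. Over function fields the stabilized trace formula is not available in the literature. Lomelí [Lo] constructed the base change of globally generic representations, and geometric methods give strong results on everywhere unramified forms [AR]. As far as we know, the formula was open for unitary groups of general rank.

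**1.2.** We treat only unitary groups and tempered parameters, and we assume that the characteristic $p$ is large. More precisely, fix $p_0(n)\ge n+1$ such that characters of $\mathrm{GL}_n$ and of unitary groups in $n$ variables are locally integrable over local fields of characteristic $p>p_0(n)$. Such an integer exists by [CGH, Theorem 2.2]. We use this only to know that irreducible characters are linearly independent on the regular semisimple set. Elsewhere $p>n+1$ suffices.

**1.3.** Here is the method. The trace of an operator with cuspidal kernel is the integral of the kernel along the diagonal. We multiply the integrand by a theta series $\sum_{\xi\in V}\Phi(tg^{-1}\xi)$, which is constant on its support when $t$ is small. Conjugacy classes are thereby replaced by orbits of pairs $(\gamma,\xi)$. The regular pairs have trivial stabilizers, so no truncation and no weights are needed.

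The Jacquet–Rallis fundamental lemma carries the resulting sum to the linear group. There, for small $t$, it splits into terms indexed by the decompositions $n=a+b$. These play the role of the endoscopic groups $U(a)\times U(b)$, and each of them unfolds to Asai integrals.

**1.4. The multiplicity formula.** — Let $E/F$ be a quadratic extension of global function fields of odd characteristic, with character $\eta$. Let $\mu$ be a unitary character of $\mathbb A_E^\times/E^\times$ extending $\eta$, chosen as in §2.1. A *parameter* is an isobaric sum
$$\Pi=\Pi_1\boxplus\dots\boxplus\Pi_r$$
of distinct unitary cuspidal representations of groups $\mathrm{GL}_{n_i}(\mathbb A_E)$, with $\sum n_i=n$, such that each Asai function $L(s,\Pi_i,\mathrm{As})$ has a pole at $s=1$.

At each place $v$ there is a component group $\mathcal S_{\Pi_v}$, and $\Pi_{i,v}$ defines an element $[\Pi_{i,v}]$ of it. To each character $\rho_v$ of $\mathcal S_{\Pi_v}$, Theorem 5.1.1 attaches a hermitian space $V_{\rho_v}$ and an irreducible tempered representation $\pi(\Pi_v,\rho_v)$ of $U(V_{\rho_v})$. These are the packets of [Mo, KMSW], transported from close local fields.

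Let $V$ be a hermitian space of dimension $n$ over $E$. Let $\mathcal A_{\rm temp}(V)$ be the sum of the cuspidal representations $\pi$ of $U(V)$ that are tempered at almost all places. Let $\mathcal A_\Pi(V)$ be the sum of the cuspidal $\pi$ such that $\pi_v\otimes\mu_w^{n-1}\simeq\Pi_w$ for almost all split places $v=w\bar w$.

**Theorem 1.4.1.** — *Suppose $p>p_0(n)$. Then $\mathcal A_{\rm temp}(V)=\bigoplus_\Pi\mathcal A_\Pi(V)$, the sum being over the parameters, and*
$$\mathcal A_\Pi(V)\simeq\bigoplus_{\rho}\ \bigotimes_v\pi(\Pi_v,\rho_v).$$
*Here $\rho=(\rho_v)$ runs over the families of characters, almost all trivial, such that $V_{\rho_v}\simeq V_v$ for all $v$ and*
$$\prod_v\rho_v([\Pi_{i,v}])=1\qquad(1\le i\le r).$$

In particular, when $\Pi$ is cuspidal, every product of members of the local packets is automorphic. Taking $\rho=1$, every tempered cuspidal representation transfers to the quasi-split form. All local components of such a representation are tempered.

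**1.5. Earlier work.** — Inserting a series in the trace formula goes back to Jacquet and Zagier [JZ]. The comparison of orbits is that of Jacquet–Rallis [JR] and Liu [Li]. Xiao [Xi] saw that it contains endoscopic transfer, and Leslie–Xiao–Zhang [LXZ] relate stable and mirabolic orbital integrals. The closest work is that of Lu [Lu], who compares a simple mirabolic trace formula with the simple stable trace formula in characteristic zero. Proposition 5.2.1 is a form of his character identity; we deduce it from [BP1].

Isolation by multipliers is taken from [BLZZ]. Propositions 4.2.1 and 7.1.2 are analogues of results of [BCZ]. Transporting packets by close fields follows Ganapathy–Varma [GV]. What we add is the exact treatment of all regular classes, elliptic or not (Sections 6 and 8). It removes every local hypothesis on $\Pi$.

**1.6. Description of the article.** — Sections 2 and 3 contain notation and facts on orbital integrals. Section 4 introduces a local linear form $\lambda_\Pi$, and Section 5 relates it to packets. Section 6 computes a global integral on the linear group geometrically. Sections 7 and 8 compute its terms spectrally. Section 9 combines the two computations.

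## 2. Notation

**2.1.** The field $F$ is either a global function field or a non-archimedean local field of any characteristic. Its residual characteristic is $p>n+1$. The quadratic étale algebra $E$ is a field when $F$ is global. Its involution is $x\mapsto\bar x$. We fix $\tau\in E^\times$ with $\bar\tau=-\tau$ and a non-trivial character $\psi$ of $F$ (of $\mathbb A/F$ in the global case). We put $\psi_E(x)=\psi(\operatorname{tr}\tau x)$. Characters such as $\eta$ and $\mu$ are composed with the determinant without comment.

In the global case we take $\tau$ to be a unit and $\mu$ to be unramified at all split places. The first choice is possible because the non-split places generate the Picard group, by Chebotarev's theorem. The second is possible because $\prod_{v\ \rm split}\mathcal O_{E,v}^\times/\mathcal O_v^\times$ embeds in the compact group $\mathbb A_E^\times/E^\times\mathbb A^\times$.

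**2.2. Groups.** — Let $G=G_n=\operatorname{Res}_{E/F}\mathrm{GL}_n$ and $H=H_n=\mathrm{GL}_n$. An index $H$ denotes intersection with $H$. Let $N\subset G$ be the upper unitriangular group, with the character $\psi_E(\sum n_{i,i+1})$. Let $\mathcal P\subset G$ be the stabilizer of the row $e_n=(0,\dots,0,1)$.

The group $G$ acts on
$$X=X_n=\{\delta\in G:\delta\bar\delta=1\}$$
by $g\cdot\delta=g\delta\bar g^{-1}$, and $X(F)=G(F)/H(F)$. We put $(gf')(\delta)=f'(g^{-1}\cdot\delta)$. Over a local field we identify a variety with its set of points.

Let $V_0$ be the hermitian space whose Gram matrix is antidiagonal with entries $1$. The character $\psi_E$ defines a Whittaker datum for $U(V_0)$. Locally, the Kottwitz sign of $U(V)$ is $\varepsilon(V)=\eta(\det V/\det V_0)^{n-1}$.

**2.3. Measures.** — Locally, $F$, $E$ and $V$ carry the measures that are self-dual for $\psi$, $\psi_E$ and $\psi(\operatorname{tr}\langle\,,\rangle)$. Linear groups carry $|\det g|^{-n}\prod dg_{ij}$, unipotent groups the product measure, and $X$ the quotient measure. The measure on $U(V)$ is defined by the invariant form which becomes $\det^{-n}\bigwedge dg_{ij}$ over $E$. Mirabolic groups carry the right Haar measure for which $|\det g|\,dg=dp\,d(e_ng)$.

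Globally, $S$ is a non-empty finite set of places. We assume that outside $S$ the extension $E/F$ and the characters $\psi,\mu$ are unramified, $\tau$ is a unit, and $V$ has a self-dual lattice. Adelic groups carry the above measures at $S$, and outside $S$ the measures giving volume $1$ to the integral points. On unipotent groups this is the Tamagawa measure.

**2.4. Elementary constants.** — A local constant is *elementary* if it is a product of powers of
$$\mu(-1),\quad\mu(2),\quad\mu(\tau),\quad\epsilon(\tfrac12,\eta,\psi),\quad|\tau|_E,$$
with exponents depending only on the dimensions involved. We write $\doteq$ for equality up to such a constant. In the global situation an elementary constant equals $1$ at split places and outside $S$, and its product over all places is $1$.

**2.5. Galois representations.** — We use the following consequences of the theorems of L. Lafforgue [LL] and V. Lafforgue [VL, §12], and of Chebotarev's theorem. Note that the places of $E$ which are split over $F$ have density one.

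1. Unitary cuspidal representations of $\mathrm{GL}_m(\mathbb A_E)$ are everywhere tempered. If their Asai function has a pole at $1$, their local parameters are conjugate-orthogonal.
2. For distinct cuspidal representations, the traces of the Satake parameters are linearly independent functions on any cofinite set of split places.
3. For every cuspidal representation $\pi$ of $U(V)$ there is an isobaric sum $\Pi$ with $\pi_v\otimes\mu_w^{n-1}\simeq\Pi_w$ at each split place where $\pi$ is unramified.

## 3. Orbital integrals

**3.1. Matching.** — Let $Y$ be the variety of triples $y=(\delta,x,x')$, where $\delta\in X$, $x$ is a row and $x'$ is a column in $F^n$. The group $H$ acts by $yh=(h^{-1}\delta h,xh,h^{-1}x')$. The invariants of $y$ are the characteristic polynomial $P_\delta$ and the numbers $x\delta^ix'$. The invariants of $(\gamma,\xi)\in U(V)\times V$ are $P_\gamma$ and the numbers $\langle\gamma^i\xi,\xi\rangle$.

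A pair $(\delta,x)$ or $(\gamma,\xi)$ is *regular* if the polynomial is separable and the vector is cyclic. A triple is regular if the polynomial is separable and both vectors are cyclic. Regular triples and regular pairs $(\gamma,\xi)$ have closed orbits and trivial stabilizers. Equality of invariants is a bijection between the regular $H(F)$-orbits in $Y(F)$ and the disjoint union, over the classes of $V$, of the regular $U(V)(F)$-orbits [JR, Li].

Let $F$ be local. Put
$$\omega(\delta,x)=\mu\big(\det(x,x\delta,\dots,x\delta^{n-1})\big),$$
so that $\omega(yh)=\eta(h)\omega(y)$. We say that $\phi\in C_c^\infty(Y)$ *matches* $f\otimes\Phi\in C_c^\infty(U(V)\times V)$ if, for regular $y$,
$$\omega(y)\int_H\phi(yh)\eta(h)\,dh=\int_{U(V)}f(g^{-1}\gamma g)\Phi(g^{-1}\xi)\,dg$$
when $y$ corresponds to $(\gamma,\xi)$, and the left side is zero when $y$ comes from another hermitian space.

On the regular sets the maps to the space of invariants are torsors. Hence every $f\otimes\Phi$ with regular support is matched by some $\phi$ with regular support. The two torsors become isomorphic over $E$, with their volume forms. So for such functions and any locally constant function $\Gamma$ of the invariants,
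$$\int_Y\phi\,\omega\,\Gamma\doteq\int_{U(V)\times V}(f\otimes\Phi)\,\Gamma.\tag{3.1.1}$$

**3.2. Two cases of matching.** — Suppose $E=F\times F$, $\tau$ is a unit and $\mu=(\mu_0,\mu_0^{-1})$ is unramified. Then $Y=U(V)\times V$ and $\omega=\mu_0(\det\delta)^{n-1}$, and $\phi$ matches $\phi\,\omega$.

Suppose $F$ has characteristic $p$, that $E/F$ and $\mu$ are unramified, and that $V$ has a self-dual lattice $\Lambda$. Give volume $1$ to $H(\mathcal O)$ and $U(\Lambda)$. Then $\mathbf 1_{Y(\mathcal O)}$ matches $\mathbf 1_{U(\Lambda)}\otimes\mathbf 1_\Lambda$. This is Yun's fundamental lemma [Yu], in the form given by Liu [Li, Theorem 1.2].

**3.3. Descent.** — Let $Q=MN_Q$ be a block triangular subgroup of $G$, with modulus $\delta_Q$, and let $X_M=X\cap M$. For $f'\in C_c^\infty(X)$ define $f'^Q\in C_c^\infty(X_M)$ by
$$f'^Q(m\cdot1)=\delta_Q(m)^{1/2}\int_{N_Q/N_{Q,H}}f'(mn\cdot1)\,dn.$$
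This operation is transitive, and $(mnf')^Q=\delta_Q(m)^{1/2}\,m f'^Q$.

Now let $Q$ be upper triangular of type $(a,b)$, where $a$ or $b$ may be zero. For $\phi=f'\otimes\Phi'$, define a function on $(X_a\times F^a)\times(X_b\times F^b)$ by
$$\phi^{a,b}(\delta_1,x_1;\delta_2,x_2)=\int_{H(\mathcal O)}\eta(k)\,(kf')^Q(\delta_1,{}^t\delta_2)\int_{F^b}\int_{F^a}\Phi'\big((x_1,u)k,\ k^{-1}(u',{}^tx_2)\big)\,du'\,du\,dk,$$
and extend by linearity. The measure $dk$ is fixed by $dh=\delta_{Q_H}(m)^{-1}dn\,dm\,dk$ for $h=nmk$.

If $\phi$ has regular support, then $\phi^{a,b}$ is supported on couples of regular pairs with coprime polynomials. All these definitions also make sense adelically.

## 4. The linear form $\lambda_\Pi$

**4.1.** In this section and the next, $F$ is local. An irreducible tempered representation $\Pi$ of $G$ is *orthogonal* if its parameter is conjugate-orthogonal [GGP]. In the split case this means $\Pi=\pi_0\otimes\pi_0^\vee$.

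The Whittaker model $\mathcal W(\Pi)$ carries the invariant scalar product $\int_{N\backslash\mathcal P}W\overline{W'}$ and the linear form
$$\beta(W)=\int_{N_H\backslash\mathcal P_H}W(p)\,dp.$$
The space $\operatorname{Hom}_H(\Pi,\mathbb C)$ has dimension at most one [Fl2, Se]. For orthogonal $\Pi$ it contains $\beta$. This is clear in the split case and known in characteristic zero [BP1]. In characteristic $p$ it is checked in §5.4.

Write $f'\in C_c^\infty(X)$ as $f'(g\cdot1)=\int_H\tilde f(gh)\,dh$. For orthogonal $\Pi$, put
$$W^\Pi_{f'}=\sum_W\overline{\beta(W)}\ \Pi(\tilde f)W,\tag{4.1.1}$$
the sum being over an orthonormal basis. The map $f'\mapsto W^\Pi_{f'}$ is $G$-equivariant. Define a linear form on $C_c^\infty(X\times F^n)$ by the absolutely convergent integral
$$\lambda_\Pi(f'\otimes\Phi)=\int_{N_H\backslash H}W^\Pi_{f'}(h)\,\Phi(e_nh)\,\eta(h)\,|\det h|\,dh.$$
In the split case $\beta$ is the canonical pairing, so $\lambda_\Pi(f'\otimes\Phi)=\operatorname{tr}\pi_0(f')\int\Phi$.

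**4.2. Induction.** — The normalization (4.1.1) is compatible with Jacquet integrals.

**Proposition 4.2.1.** — *Let $\sigma$ be a tensor product of orthogonal representations of the blocks of $M$, and let $\Pi=\operatorname{Ind}_Q^G\sigma$. The Jacquet integral of the section $g\mapsto W^\sigma_{(gf')^Q}$ is $W^\Pi_{f'}$.*

**Proof.** — Both sides are equivariant maps $C_c^\infty(X)\to\mathcal W(\Pi)$, so they are proportional. We compare them on one function. After conjugating by a permutation matrix, $Q$ is lower triangular and the Jacquet integral is taken over the opposite radical $N^+$.

Since $p$ is odd, the conductor of $\psi_E$ is $c\mathcal O_E$ with $c\in F^\times$. Let $\varpi$ be a uniformizer of $F$, take $m$ large and put $d=\varpi^{2m}/c$. Let $L$ be the lattice of matrices with $x_{ij}\in\varpi^md^{\,i-j}\mathcal O_E$. The group $J=1+L$ has the character $\chi(1+x)=\psi_E(\sum x_{i,i+1})$. For large $m$, a generic representation contains a $(J,\chi)$-eigenvector (a Howe vector; see [Ro, Le]).

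The entries $(i,j)$ and $(j,i+1)$ of $L$ are dual lattices for $\psi_E$. Translating by the columns of $J\cap N$, starting with the last, we find that an eigenvector restricted to $\mathcal P$ is supported on $N(\mathcal P\cap J)$. By the theory of the Kirillov model, the eigenspace is a line.

For a space $\mathfrak x$ of matrices defined by the vanishing of some entries, put $\nu(\mathfrak x)=\operatorname{vol}(L\cap\mathfrak x)/\operatorname{vol}(L\cap\mathfrak x_H)$. Take $\tilde f=\chi^{-1}\mathbf 1_J/\operatorname{vol}J$, so that $\Pi(\tilde f)$ projects onto the eigenline. If $\mathfrak b^-$ is the space of lower triangular matrices of size $n-1$, then
$$W^\Pi_{f'}(1)=\nu(\mathfrak b^-)^{-1}=\operatorname{vol}(J\cap N_H).\tag{4.2.1}$$
The second equality comes from the duality of entries, since the measures on $E/F$ and $F$ are dual.

The function $f'$ is supported on $J\cdot1=X\cap J$, with $f'(j\cdot1)=\chi(j)^{-1}\nu(\mathfrak g)^{-1}$. So $f'^Q$ is $\nu(\mathfrak n^+)^{-1}$ times the analogous function for $M$. Our section is a $(J,\chi)$-eigenvector. There is a non-zero eigenvector supported on $QJ$, so our section is supported there too. By (4.2.1) for $M$, its Jacquet integral at $1$ is
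$$\operatorname{vol}(J\cap N^+)\,\nu(\mathfrak n^+)^{-1}\operatorname{vol}(J\cap M\cap N_H)=\operatorname{vol}(J\cap N_H).\qquad\square$$

## 5. Local packets

**5.1. The main statement.** — Let $\Pi$ be orthogonal. Then $\Pi\otimes\mu^{1-n}$ defines a tempered $L$-parameter for unitary groups in $n$ variables [GGP, §8]. Let $\mathcal S_\Pi$ be the component group of its centralizer; it is trivial in the split case. A decomposition $\Pi=\Pi_1\times\Pi_2$ into orthogonal representations of $G_a$ and $G_b$ gives an element $[\Pi_2]\in\mathcal S_\Pi$, acting by $-1$ on the second summand. Every element arises in this way.

**Theorem 5.1.1.** — *There are elementary constants $c_{a,b}$ with the following property. For each orthogonal $\Pi$ there are pairwise distinct couples $(V_\rho,\pi(\Pi,\rho))$, indexed by the characters $\rho$ of $\mathcal S_\Pi$, where $\pi(\Pi,\rho)$ is an irreducible tempered representation of $U(V_\rho)$, such that:*

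1. *For $\Pi=\Pi_1\times\Pi_2$ as above and matching functions $\phi$ and $f\otimes\Phi$ with regular support,*
$$(\lambda_{\Pi_1}\otimes\lambda_{\Pi_2})(\phi^{a,b})=c_{a,b}\,\varepsilon(V)\sum_{\rho:\,V_\rho\simeq V}\rho([\Pi_2])\operatorname{tr}\pi(\Pi,\rho)(f)\int_V\Phi.$$
2. *If all data are unramified, $\pi(\Pi,\rho)$ is spherical exactly when $\rho=1$.*

When $p>p_0(n)$, assertion 1 characterizes the $\pi(\Pi,\rho)$.

The split case is needed only under the assumptions of §3.2. There we take $\pi(\Pi,1)=\pi_0\otimes\mu_0^{1-n}$. Assertion 1 is then the formula for an induced character, since characters of $\mathrm{GL}_b$ are invariant under transposition.

From now on $E$ is a field. In characteristic zero we take the packets of [Mo, Theorem 2.5.1] and [KMSW, Theorem 1.6.1], normalized by our Whittaker datum. They satisfy assertion 2. Their stable character is a function $\Theta_\Pi$ of the characteristic polynomial:
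$$\Theta_\Pi(P_\gamma)=\varepsilon(V)\sum_{\rho:\,V_\rho\simeq V}\Theta_{\pi(\Pi,\rho)}(\gamma).$$

**5.2. The stable identity in characteristic zero.** —

**Proposition 5.2.1.** — *If $F$ has characteristic zero, then on regular pairs the distribution $\lambda_\Pi$ is $\doteq$ the function $\omega(\delta,x)\,\Theta_\Pi(P_\delta)$.*

**Proof.** — The case $n=1$ is immediate. Let $n\ge2$ and put $\lambda^0(f')=\int_{N_H\backslash\mathcal P_H}W^\Pi_{f'}\,\eta$. By equivariance under $H$, it suffices to prove
$$\lambda^0(f')\doteq\int_Xf'(\delta)\,\omega(\delta,e_n)\,\Theta_\Pi(P_\delta)\,d\delta\tag{5.2.1}$$
for $f'$ supported near a point $\delta$ such that $(\delta,e_n,{}^te_n)$ is regular.

This triple corresponds to a pair $(\gamma,\xi)$ in some $V$, with $\langle\xi,\xi\rangle=1$. Let $V'=\xi^\perp$. Choose a Jacquet–Rallis transfer $f$ of $f'$ supported near $\gamma$: its $U(V')$-orbital integrals are the $H_{n-1}$-orbital integrals of $f'\omega$. As in (3.1.1), the right side of (5.2.1) is $\doteq\varepsilon(V)\sum_\pi\operatorname{tr}\pi(f)$, where $\pi$ runs over the packet of $\Pi$ on $V$.

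Let $e$ and $e'$ be the idempotents of small compact open subgroups of $U(V')$ and $G_{n-1}$. Let $\Sigma$ be the base change of a tempered packet in $n-1$ variables. Let $W'_\Sigma$ be the Whittaker function for $\psi_E^{-1}$ attached to $e'$ as in (4.1.1), with $\beta$ twisted by $\eta^n$. The relative characters of [BP1], evaluated on the matching functions $e\otimes f$ and $e'\otimes\mu^{n-1}\tilde f$, are
$$J(\sigma,\pi)=\int_{U(V')}\operatorname{tr}\big(\sigma(h)\sigma(e)\big)\operatorname{tr}\big(\pi(h)\pi(f)\big)\,dh,$$
$$I(\Sigma)=\int_{N_{n-1}\backslash G_{n-1}}W'_\Sigma(g)\,W^\Pi_{f'}(g)\,\mu(g)^{1-n}\,dg.$$
We use three results of Beuzart-Plessis.

(a) We have $I(\Sigma)\doteq\varepsilon(V)\sum_{\sigma,\pi}J(\sigma,\pi)$, where $\sigma$ runs over the packet of $\Sigma$ on $V'$. Indeed, over the two possible spaces exactly one couple $(\sigma,\pi)$ is distinguished, and $J$ vanishes for the others [BP2]. For that couple we apply [BP1, Theorem 4], whose explicit constant is $\doteq\eta(\det V')^{n-1}$. On the other space the transfer of $f'$ is zero.

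(b) The Plancherel density of $U(V')$ at $\sigma$ depends only on $\Sigma$ [BP1, Theorem 3]. Let $d\Sigma$ be the resulting measure on the $\Sigma$.

(c) The same measure is the Plancherel measure of $H_{n-1}\backslash G_{n-1}$ [BP1, Theorem 2]. The Whittaker form of that theorem, from which it is deduced there, reads
$$\int W'_\Sigma(g)\,d\Sigma\doteq\int_{N_{n-1}/N_{n-1,H}}\int_{H_{n-1}}e'(g^{-1}uh)\,\psi_E(u)^{-1}\eta(h)^n\,dh\,du.$$

Integrate (a) against $d\Sigma$. The support is compact and the integrals converge absolutely. By (b) and Plancherel inversion, the right side gives $\varepsilon(V)\sum_\pi\operatorname{tr}\pi(f)$. By (c), the left side unfolds to $\lambda^0(f')$, up to an elementary constant. $\square$

**5.3. Proof of Theorem 5.1.1 in characteristic zero.** — Consider the factorizations $P_\gamma=P_1P_2$ into conjugate-reciprocal polynomials of degrees $a$ and $b$. Let $R$ be the resultant of $P_1,P_2$ and let $V_2=\ker P_2(\gamma)$. The endoscopic character identity ([Mo, Theorem 3.2.1], [KMSW, Theorem 1.6.1]) reads
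$$\varepsilon(V)\sum_\rho\rho([\Pi_2])\,\Theta_{\pi(\Pi,\rho)}(\gamma)\doteq\sum_{P_\gamma=P_1P_2}\frac{\eta(\det V_2)}{\mu(R)\,|R|_E^{1/2}}\ \Theta_{\Pi_1}(P_1)\,\Theta_{\Pi_2}(P_2).\tag{5.3.1}$$

We have used the explicit transfer factor [Wa2, §1.10] for the embedding twisted by $(\mu^{-b},\mu^{-a})$. To put it in the above shape, write the form on $V_2\simeq E[\gamma_2]$ as $\operatorname{tr}(c\,x\bar y)$, let $\mathrm N$ be the norm to $E$, and use
$$\mu\big(\mathrm N(cP_\gamma'(\gamma_2))\big)\doteq\mu(R)\,\eta(\det V_2)\,\mu(\det\gamma_2)^{b-1},$$
$$\mu(P_j(-1))^2\doteq\mu(\det\gamma_j),\qquad\mu(R)^2\doteq\mu(\det\gamma_1)^b\mu(\det\gamma_2)^a.$$
The pinning of $U(V_0)$ and the Whittaker normalization contribute elementary constants.

Now apply Proposition 5.2.1 to both factors of $\phi^{a,b}$. The map $(k,\delta)\mapsto k^{-1}\delta k$ from $H(\mathcal O)\times^{Q_H(\mathcal O)}(X\cap Q)$ to $X$ is étale where $P_\delta$ is separable. Its fibre is the set of factorizations $P_\delta=P_1P_2$, and its Jacobian is $\doteq|R|_E^{1/2}$.

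To compute the integrand we may conjugate by $N_{Q,H}$ and suppose $\delta=(\delta_1,\delta_2)$, $x=(x_1,x_2)$ and $x'=(x_1',x_2')$. The Vandermonde formula gives
$$\omega(\delta,x)\doteq\mu(R)\,\omega(\delta_1,x_1)\,\omega(\delta_2,x_2).$$
The Gram determinant of $V_2$ is $\det(x_2\delta_2^{i-j}x_2')=\det(x_2\delta_2^i)\,\overline{\det(\delta_2^jx_2')}$, so that
$$\omega(\delta_2,x_2)=\eta(\det V_2)\,\omega({}^t\delta_2,{}^tx_2').$$
Therefore $(\lambda_{\Pi_1}\otimes\lambda_{\Pi_2})(\phi^{a,b})\doteq\int_Y\phi\,\omega\,\Gamma$, where $\Gamma$ is the right side of (5.3.1). We conclude by (3.1.1). $\square$

**5.4. Passage to characteristic $p$.** — Let $F=\mathbb F_q((\varpi))$ and $F_m=W(\mathbb F_q)[1/p](p^{1/m})$. The rings of integers agree modulo the $m$-th power of the maximal ideal. For large $m$ we transport $E,\tau,\mu,V$ to $F_m$. We choose $\psi_m$ to agree with $\psi$ on larger and larger lattices. We may pass to subsequences freely.

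*Test functions.* Any given test function transports to $F_m$ for large $m$. Descent, and orbital integration of functions with regular support, are integrations along smooth maps over compact sets. By Hensel's lemma they are computed by the same finite sums over $F$ and over $F_m$ for large $m$. So matching is preserved (compare [BI]).

*The linear group.* For each level and large $m$, the Hecke algebras over $F$ and $F_m$ are isomorphic, by a map matching double cosets [Ka, Ga]. Thus $\Pi$ defines a representation $\Pi_m$. Its parameter corresponds to that of $\Pi$ under Deligne's isomorphism [De], by [ABPS, §6]. Hence $\Pi_m$ is orthogonal and $\mathcal S_{\Pi_m}=\mathcal S_\Pi$. Elementary constants are preserved.

*The packets.* Since $p>n+1$, the depth of $\pi(\Pi_m,\rho)$ equals that of its parameter [Oi], and so is bounded independently of $m$. These representations therefore define simple modules over one fixed Hecke algebra of $U(V_\rho)(F)$.

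Only finitely many modules occur. Indeed, $\pi(\Pi_m,\rho)$ is a summand of a representation induced from $\sigma_m\otimes\pi_m'$, where $\sigma_m$ is the transport of a fixed tempered representation of a linear group and $\pi'_m$ is a discrete series of bounded depth. The isomorphisms of Hecke algebras preserve discrete series, and there are finitely many of a given level [Wa1, VIII.1.2]. They also commute with Jacquet functors, which are computed by positive double cosets [BK, §7], and hence with induction.

So along a subsequence the modules are constant. They define distinct irreducible tempered representations $\pi(\Pi,\rho)$ satisfying assertion 2. The right side of assertion 1 is the same over $F$ and $F_m$ for large $m$.

*Whittaker functions.* Let $K\subset G$ be a small principal congruence subgroup, with idempotent $e_K$. Choose a diagonal matrix $t_0$ which conjugates the simple root subgroups of $K$ onto the conductor of $\psi_E$, and put $\ell(W)=W(t_0)$. By the Iwahori factorization, $W\in\mathcal W(\Pi)^K$ is supported on the cosets $Nt_0dk$ with $d$ diagonal and dominant and $k\in G(\mathcal O)$, and
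$$W(t_0dk)=\ell\big(\Pi(e_K)\Pi(dk)W\big).\tag{5.4.1}$$
So the scalar product, $\beta$ and $\lambda_\Pi$ are series which depend only on the Hecke module $\Pi^K$ and on $\ell$. By temperedness they converge absolutely for every linear form $\ell$ on $\Pi^K$, and they are continuous in $\ell$.

Rescale the forms $\ell_m$ attached to $\Pi_m$ so that they converge to some $\ell_\infty\ne0$. With $\ell_\infty$, formula (5.4.1) defines a map from $\Pi^K$ to Whittaker functions on $G$. This map commutes with the Hecke algebra, because each instance of that assertion is a finite identity valid over $F_m$ for large $m$. By uniqueness of the Whittaker model, $\ell_\infty$ is a multiple of $\ell$ (compare [Le]).

It follows that $\beta$ is $H$-invariant and that $\lambda_{\Pi_m}$ tends to $\lambda_\Pi$ on transported test functions. Applying this to $\Pi_1$ and $\Pi_2$, we obtain assertion 1 in the limit. $\square$

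## 6. A geometric computation

**6.1. The statement.** — From now on $F$ is global. Let $\phi=\bigotimes_{v\in S}\phi_v\otimes\phi^S\in C_c^\infty(Y(\mathbb A))$, each $\phi_v$ having regular support. Fix a split place $v_0\notin S$. For $t\in F_{v_0}^\times$ put $\phi_t(\delta,x,x')=\phi(\delta,tx,tx')$ and
$$I(t)=\int_{H(F)\backslash H(\mathbb A)}\sum_{y\in Y(F)}\phi_t(yh)\,\eta(h)\,dh.$$
This is a finite sum of regular orbital integrals. For $a+b=n$, put
$$Z_{a,b}(s_1,s_2)=\int\sum_{y_1,y_2}\phi^{a,b}(y_1h_1;y_2h_2)\,\eta(h_1)\eta(h_2)\,|\det h_1|^{s_1}|\det h_2|^{s_2}\,dh_1\,dh_2.$$
The integral is over the automorphic quotient of $H_a\times H_b$, and $y_j=(\delta_j,x_j)$ runs over rational pairs.

**Theorem 6.1.1.** — *The integrals $Z_{a,b}$ converge for $\operatorname{Re}s_j>1$ and are rational in $q^{-s_1},q^{-s_2}$. For $|t|$ small enough, $|t|^{2n}I(t)$ is the value at $s=0$ of*
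$$\sum_{a+b=n}|t|^{(b-a)s}\,Z_{a,b}(1+s,1-s).$$

A non-elliptic polynomial contributes poles at $s=0$ to several terms. We never need to separate these contributions.

**6.2. The case of one field.** — Let $A$ be a global function field and $\chi$ an idele class character of finite order. Let $\Psi\in C_c^\infty(\mathbb A_A^2)$ vanish when one of the variables is zero. Let $\Psi^+$ and $\Psi^-$ be its integrals over the second and the first variable. Let $Z(\cdot,s)$ denote Tate's integral for $\chi$.

**Lemma 6.2.1.** — *If $t$ is an idele of small enough norm with $\chi(t)=1$, then*
$$|t|^2\int_{\mathbb A_A^\times/A^\times}\sum_{x,x'\in A}\Psi(t\alpha x,t\alpha^{-1}x')\,\chi(\alpha)|\alpha|^s\,d\alpha=|t|^{-s}Z(\Psi^+,1+s)+|t|^sZ(\Psi^-,1-s).$$

**Proof.** — Where $|\alpha|\ge1$, the idele $t\alpha^{-1}$ is small. By Riemann–Roch the sum over $x'$ is then exactly $|t|^{-1}|\alpha|\,\Psi^+(t\alpha x)$. This part of the left side is therefore
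$$|t|^{-s}Z(\Psi^+,1+s)-|t|\int_{|\alpha|<1}\sum_x\Psi^+(t\alpha x)\,\chi(\alpha)|\alpha|^{1+s}\,d\alpha.$$
In the last integral $t\alpha$ is small, so the subtracted term equals $\big(\int\Psi\big)\int_{|\alpha|<1}\chi(\alpha)|\alpha|^sd\alpha$.

In the same way, the part $|\alpha|<1$ of the left side is $|t|^sZ(\Psi^-,1-s)-\big(\int\Psi\big)\int_{|\alpha|\ge1}\chi(\alpha)|\alpha|^sd\alpha$. The two geometric series are opposite rational functions. $\square$

**6.3. Proof of Theorem 6.1.1.** — Insert $|\det h|^s$ in $I(t)$; this gives a Laurent polynomial in $q^{-s}$. Only finitely many polynomials $P$ contribute, and they are separable. Fix one, and fix $\delta\in X(F)$ with $P_\delta=P$.

The algebra $A=E[\delta]\cap M_n(F)$ is étale of degree $n$, and $A^\times$ is the centralizer of $\delta$ in $H$. Rows and columns are free $A$-modules of rank one, and we identify both with $A$. The contribution of $P$ is
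$$\int_{\mathbb A_A^\times\backslash H(\mathbb A)}\ \int_{\mathbb A_A^\times/A^\times}\sum_{x,x'\in A}\phi\big((\delta,t\alpha x,t\alpha^{-1}x')h\big)\,\eta(\alpha h)\,|\det\alpha h|^s\,d\alpha\,dh.$$

The outer integral is a finite sum. For each $h$, the function $(x,x')\mapsto\phi((\delta,x,x')h)$ is a finite sum of tensor products over the field factors of $A$. By regularity of the support at $S$, we may take each factor to vanish on the axes. Apply Lemma 6.2.1 to each field factor and expand the product.

The terms correspond to the decompositions $A=A_1\times A_2$, where $A_1$ collects the factors for which $\Psi^+$ is chosen. Equivalently, they correspond to the factorizations $P=P_1P_2$. Let $a,b$ be the degrees, and choose a rational basis in which $\delta$ lies in the Levi subgroup $M$ of type $(a,b)$. The term is $|t|^{(b-a)s}$ times the value at $(s_1,s_2)=(1+s,1-s)$ of
$$\int_{H(\mathbb A)}\int_{\mathbb A^b}\int_{\mathbb A^a}\phi\big((\delta,(1,u),(u',1))h\big)\,\eta(h)\,|\det m_1|^{s_1-1}|\det m_2|^{1-s_2}\,du'\,du\,dh,\tag{6.3.1}$$
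where $h=n(m_1,m_2)k$. Indeed, replacing $h$ by $\alpha h$ changes $du'\,du$ by $|\alpha_1||\alpha_2|^{-1}$. So (6.3.1) is a finite sum of products of Tate integrals at $s_1$ and $s_2$. In particular it converges for $\operatorname{Re}s_j>1$ and is rational.

The group $N_{Q,H}$ acts on $u$ and $u'$ by translations. Since $P_1$ and $P_2$ are coprime, $n\mapsto n^{-1}\delta n$ is an affine isomorphism over $F$ onto the fibre of $X\cap Q\to X_M$ above $\delta$. It preserves Tamagawa measures. Hence the integrals over $n,k,u,u'$ produce $\phi^{a,b}$. With $h_1=m_1$ and $h_2={}^tm_2^{-1}$, the expression (6.3.1) becomes
$$\int_{H_a(\mathbb A)\times H_b(\mathbb A)}\phi^{a,b}(y_1h_1;y_2h_2)\,\eta(h_1)\eta(h_2)\,|\det h_1|^{s_1}|\det h_2|^{s_2}\,dh_1\,dh_2,$$
where $y_j$ is a regular pair with polynomial $P_j$.

The regular pairs with a given polynomial form one free rational orbit. Summing over $(P_1,P_2)$ therefore gives $Z_{a,b}$. $\square$

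## 7. Poincaré series on $X$

**7.1. The statements.** — Let $\Pi=\boxplus_{i=1}^r\Pi_i$, where the $\Pi_i$ are distinct, unitary, cuspidal and conjugate self-dual. We do not yet assume that $\Pi$ is a parameter. Suppose $\Pi$ is unramified outside $S$, and put $\Pi_I=\boxplus_{i\in I}\Pi_i$.

Write $\mathrm{As}^-=\mathrm{As}\otimes\eta$. In the factorization $L(s,\Pi_i\times\Pi_i^\vee)=L(s,\Pi_i,\mathrm{As})L(s,\Pi_i,\mathrm{As}^-)$, one factor has a simple pole at $1$ and the other is finite and non-zero there.

Let $\mathcal H$ be the restricted tensor product of the spherical Hecke algebras of $G$ at the split places outside $S$. We write $T(\Pi)$ for the eigenvalue of $T\in\mathcal H$. For a standard Levi subgroup $M$ and $f'\in C_c^\infty(X_M(\mathbb A))$, put
$$\theta_{f'}(g)=\sum_{\delta\in X_M(F)}f'(g^{-1}\cdot\delta).$$

Recall the *cuspidal components* of a smooth function on $M(F)\backslash M(\mathbb A)$. Let $\sigma$ be a cuspidal representation of a standard Levi subgroup, and let $z\mapsto\sigma_z$ be its twists by the torus $\mathcal T$ of unramified characters. Integrate the function against the pseudo-Eisenstein series built from polynomial sections of $\operatorname{Ind}(\sigma_z)^\vee$. At each level this gives a linear form on a finite $\mathbb C[\mathcal T]$-module. Only finitely many such families occur at a given level, and the components determine the function [MW, I.3.7].

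We say that the function is *of type $\Pi$* if its components factor through evaluation at the points where $\sigma_z$ is the tensor product of the $\Pi_i$ in some order. Such a function generates an admissible representation, so it is an automorphic form.

**Proposition 7.1.1.** — *For each compact open $K'_S\subset G(F_S)$ there is $T\in\mathcal H$ with $T(\Pi)=1$ and the following property. If $f'_S$ is $K_S'$-invariant and $f'=f_S'\otimes T\mathbf 1_{X(\mathcal O^S)}$, then $\theta_{f'^Q}$ is of type $\Pi$ for every standard $Q$.*

**Proposition 7.1.2.** — *Let $Q$ be standard with Levi subgroup $M=G_a\times G_b$. Let $f'=f'_S\otimes(T\mathbf 1_{X(\mathcal O^S)})^Q$ be a function on $X_M(\mathbb A)$, with $T(\Pi)=1$, such that $\theta_{f'}$ is of type $\Pi$. If $\Pi$ is not a parameter, then $\theta_{f'}=0$. If it is, the Whittaker function of $\theta_{f'}$ is*
$$2^{-r}\sum_I\frac{W_{f_S'}^{\Pi_I\otimes\Pi_{I^c}}\otimes W_I^S}{L^S(1,\Pi_I,\mathrm{As}^-)\,L^S(1,\Pi_{I^c},\mathrm{As}^-)}.$$
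*Here $I$ runs over the subsets with $\sum_{i\in I}n_i=a$, and $W_I^S$ is the spherical Whittaker function of $\Pi_I\otimes\Pi_{I^c}$ with value $1$ at the identity.*

**7.2. Constant terms.** —

**Lemma 7.2.1.** — *If $\theta_{f'}$ is of type $\Pi$, its constant term along a standard parabolic subgroup $Q=LN_Q$ takes at $lg$ the value $\delta_Q(l)^{1/2}\theta_{(gf')^Q}(l)$. In particular $\theta_{f'^Q}$ is of type $\Pi$.*

**Proof.** — The group $Q(F)$ acts transitively on $(X\cap Q)(F)$. By unfolding, the stated function is the contribution of the $\delta\in Q(F)$ to the constant term.

Replace $l$ by $zl$, where $z$ is a square in the centre of $L_H(\mathbb A)$, deep in the positive chamber. Since $f'$ has compact support, only the $\delta\in Q(F)$ then contribute. So the two sides agree at $zlg$.

Both sides transform under $z$ by $\delta_Q(z)^{1/2}$. For the constant term this holds because $\theta_{f'}$ is of type $\Pi$ and the central characters of the $\Pi_i$ are trivial on norms. $\square$

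**7.3. Proof of Proposition 7.1.1.** — By Lemma 7.2.1 it suffices to treat $Q=G$. Put $T^*(g)=T(\bar g^{-1})$. At a split place $X$ is the group $\mathrm{GL}_n$, and $T\mathbf 1=T^*\mathbf 1$. So the cuspidal components of $\theta_{f_S'\otimes\mathbf 1}$ are killed by the ideal $\mathfrak j\subset\mathbb C[\mathcal T]$ generated by the functions $T(\sigma_z)-T^*(\sigma_z)$.

Consider a point where $\sigma_z=\bigotimes\Pi_i$, with local coordinates $\epsilon_i$ given by the twists $\Pi_i|\cdot|^{\epsilon_i}$. Let $a_i(w)$ be the trace of the Satake parameter of $\Pi_{i,w}$. Then $\mathfrak j$ contains the functions
$$\sum_i(q_w^{-\epsilon_i}-q_w^{\epsilon_i})\,a_i(w).$$
By §2.5 their differentials span the cotangent space. So the point is isolated and reduced in $\operatorname{Spec}\mathbb C[\mathcal T]/\mathfrak j$.

Thus $\mathbb C[\mathcal T]/\mathfrak j=\mathbb C^d\times B$, where the first factor collects these points. The algebra $B$ is finite over $\mathcal H$, and by §2.5 none of its points has eigenvalue $\Pi$. By Nakayama's lemma some $T$ with $T(\Pi)=1$ kills $B$. Take the product of these elements over the finitely many families. $\square$

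**7.4. Proof of Proposition 7.1.2.** — We first project $\theta_{f'}$ onto one conjugate self-dual cuspidal representation $\Sigma$ of a group $G$, for $f'=f_S'\otimes\mathbf 1$. Let $z\in\mathbb A^\times$ be a square with $|z|>1$, and work modulo $z^{\mathbb Z}$. Let $\mathrm{Per}(\varphi)$ be the integral of $\varphi$ over $z^{\mathbb Z}H(F)\backslash H(\mathbb A)$. By unfolding, the projection is
$$\sum_\varphi\frac{\overline{\mathrm{Per}(\varphi)}}{\langle\varphi,\varphi\rangle}\,\Sigma(\tilde f)\varphi,$$
summed over an orthogonal basis.

Take residues at $s=1$ in the Asai integral [Fl1] and in the Rankin–Selberg integral [JS]. If $\varphi$ has Whittaker function $W_S\otimes W^S$, we get
$$\mathrm{Per}(\varphi)=\log|\det z|_F\cdot\operatorname*{Res}_{s=1}L^S(s,\Sigma,\mathrm{As})\cdot\beta_S(W_S),$$
$$\langle\varphi,\varphi\rangle=\log|\det z|_E\cdot\operatorname*{Res}_{s=1}L^S(s,\Sigma\times\Sigma^\vee)\cdot\langle W_S,W_S\rangle.$$
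So the projection vanishes if the Asai function has no pole. Otherwise, since $|\det z|_E=|\det z|_F^2$, its Whittaker function is
$$\tfrac12\,L^S(1,\Sigma,\mathrm{As}^-)^{-1}\ W^\Sigma_{f_S'}\otimes W^S.\tag{7.4.1}$$

Now return to the proposition. Every automorphic form is a combination of derivatives of cuspidal Eisenstein series [MW, Appendix II]. At the points in question these series are holomorphic, and the different orderings are related by functional equations. Since the $\Pi_i$ are distinct, a form of type $\Pi$ on $M$ is therefore a sum over $I$ of Eisenstein series. The section defining the $I$-th series is the part of the constant term belonging to one ordering of the $\Pi_i$ in which $I$ comes first.

By Lemma 7.2.1, this section is computed by (7.4.1) on each of the $r$ blocks; the element $T$ acts by $T(\Pi)=1$. The section vanishes if $\Pi$ is not a parameter.

The Whittaker function of the Eisenstein series is the Jacquet integral of the section. At the places of $S$ it is given by Proposition 4.2.1. Outside $S$, the Casselman–Shalika formula gives the factor $\prod L^S(1,\Pi_i\times\Pi_j^\vee)^{-1}$, over the $i<j$ lying both in $I$ or both in $I^c$ [Sh, §7.1]. Finally,
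$$L(s,\Pi_I,\mathrm{As}^-)=\prod_{i\in I}L(s,\Pi_i,\mathrm{As}^-)\prod_{i<j\text{ in }I}L(s,\Pi_i\times\Pi_j^\vee).\qquad\square$$

## 8. A spectral computation

**8.1. Unfolding.** — The forms $\theta_{f'}$ are in general not cuspidal. A support condition at one place nevertheless allows Flicker's unfolding.

**Proposition 8.1.1.** — *Let $f'\otimes\Phi\in C_c^\infty(X(\mathbb A)\times\mathbb A^n)$ be supported, at some place, on regular pairs. Suppose that $\theta=\theta_{f'}$ is an automorphic form, with Whittaker function $W$. Then, as Laurent series in $q^{-s}$,*
$$\int_{H(F)\backslash H(\mathbb A)}\theta(h)\sum_{x\in F^n}\Phi(xh)\,\eta(h)|\det h|^s\,dh=\int_{N_H(\mathbb A)\backslash H(\mathbb A)}W(h)\,\Phi(e_nh)\,\eta(h)|\det h|^s\,dh.$$

**Proof.** — The term $x=0$ does not contribute, so the left side unfolds to an integral over $\mathcal P_H(F)\backslash H(\mathbb A)$. Write $h=ph_0$, where $p\in\mathcal P_H(\mathbb A)$ and $h_0$ is a scalar times an integral matrix. We may suppose $\Phi(e_nh_0)\ne0$.

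For $j<n$, embed $H_j$ in the upper left corner. Let $N^{(j)}\subset G$ be the unipotent radical of type $(j,1,\dots,1)$. An element $m\in H_j(\mathbb A)$ defines a vector bundle $\mathcal M$ on the curve of $F$.

*Claim.* There is a constant $C$, independent of $h_0$, such that $\theta(umh_0)=0$ for all $u\in N^{(j)}(\mathbb A)$ as soon as the largest slope of $\mathcal M$ exceeds $C$.

Indeed, $um$ defines a bundle $\mathcal E$ on the curve of $E$. It contains $\mathcal M_E$, and the quotient is an iterated extension of trivial line bundles. A contributing $\delta$ is a map $\bar{\mathcal E}\to\mathcal E(D)$, where the divisor $D$ depends only on $f'$.

Suppose the largest slope of $\mathcal M$ is large. Then some step $\mathcal M'\ne0$ of its Harder–Narasimhan filtration has the following property: all slopes of $\mathcal M'_E$ exceed those of $(\mathcal E/\mathcal M_E')(D)$. So $\delta$ preserves the generic fibre of $\mathcal M_E'$. This subspace lies in the span of the first $j$ coordinates, on which $u$ acts trivially. Hence, at every place, $(um)^{-1}\cdot\delta$ preserves a non-zero subspace killed by $e_n$, and $e_n$ is not cyclic for it. This contradicts the support condition and proves the claim.

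Let $\theta_j$ be the Fourier coefficient of $\theta$ along $N^{(j)}$ for the character $\psi_E(u_{j,j+1}+\dots+u_{n-1,n})$. Thus $\theta_1=W$, and we put $\theta_n=\theta$. Let $U_{j+1}$ be the unipotent radical of the mirabolic subgroup of $G_{j+1}$. Expand $\theta_{j+1}$ along $U_{j+1}$ and integrate over $U_{j+1,H}$. Only the characters with coefficients in $F$ survive:
$$\int_{U_{j+1,H}(F)\backslash U_{j+1,H}(\mathbb A)}\theta_{j+1}(umh_0)\,du=\theta_j^0(mh_0)+\sum_{\gamma\in\mathcal P_{j,H}(F)\backslash H_j(F)}\theta_j(\gamma mh_0).$$

Here $\theta_j^0$ is a Fourier coefficient of the constant term of $\theta$ of type $(j,n-j)$. Since $\theta$ is automorphic, $z\mapsto\theta_j^0(zmh_0)$ is a finite function on the centre of $H_j(\mathbb A)$. By the claim it vanishes for large $|z|$. So it vanishes identically.

We can therefore unfold for $j=n-1,\dots,1$ exactly as for a cusp form. All interchanges are legitimate. By the claim, in each degree only finitely many bundles $\mathcal M$ contribute. By smoothness, the sum over $\gamma$ is finite for each of them. Finally, $|\det m|$ and the norm of the scalar in $h_0$ are bounded above. $\square$

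**8.2. The value of $Z_{a,b}$.** — Let $\phi_v$, for $v\in S$, have regular support. Choose a principal congruence subgroup $K_S'$ fixing all the functions $\phi_S(\cdot,x,x')$. Let $T$ be as in Proposition 7.1.1, and take $\phi^S=T\mathbf 1_{X(\mathcal O^S)}\otimes\mathbf 1$.

**Corollary 8.2.1.** — *If $\Pi$ is not a parameter, then $Z_{a,b}=0$. If it is, $Z_{a,b}$ is holomorphic at $(1,1)$ and*
$$Z_{a,b}(1,1)=2^{-r}\sum_{I:\ \sum_{i\in I}n_i=a}\ \prod_{v\in S}(\lambda_{\Pi_{I,v}}\otimes\lambda_{\Pi_{I^c,v}})(\phi_v^{a,b}).$$

**Proof.** — Write $\phi^{a,b}$ as a finite sum of functions $f'\otimes\Phi_1\otimes\Phi_2$, where the $\Phi_j$ are characteristic functions of small boxes and $f'$ is a slice of $\phi^{a,b}$. Each term has regular support at $S$.

Up to transposition of $\delta_2$, the slice $f'$ is a combination of descents covered by Proposition 7.1.1. Transposition composes $\theta_{f'}$ with $g_2\mapsto{}^t\bar g_2^{-1}$, which preserves each $\Pi_i$. It also fixes spherical functions. So $\theta_{f'}$ is of type $\Pi$ and Proposition 7.1.2 applies.

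Now apply Proposition 8.1.1 in each variable. Outside $S$, the integral of $W_I^S$ is $L^S(s_1,\Pi_I,\mathrm{As}^-)L^S(s_2,\Pi_{I^c},\mathrm{As}^-)$ [Fl1]. This is holomorphic at $(1,1)$ and cancels the denominator there. The integrals at $S$ converge for $\operatorname{Re}s_j>0$ and give the forms $\lambda$. $\square$

## 9. End of the proof of the multiplicity formula

**9.1. The trace identity.** — Keep $\Pi$ as in §7.1 and define $\mathcal A_\Pi(V)$ as in §1.4. Let $K^S$ be the stabilizer of the self-dual lattices outside $S$.

**Theorem 9.1.1.** — *For $v\in S$, let $\phi_v$ and $f_v\otimes\Phi_v$ be matching functions with regular support. If $\Pi$ is a parameter, then*
$$\operatorname{tr}\big(f_S\mid\mathcal A_\Pi(V)^{K^S}\big)\int\Phi_S=2^{-r}\sum_{I\subset\{1,\dots,r\}}\ \prod_{v\in S}(\lambda_{\Pi_{I,v}}\otimes\lambda_{\Pi_{I^c,v}})(\phi_v^{a,b}),$$
*where $a=\sum_{i\in I}n_i$ and $b=n-a$. If $\Pi$ is not a parameter, the left side is zero.*

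**Proof.** — By §3.2, for $T\in\mathcal H$ the function $T\mathbf 1\otimes\mathbf 1$ matches $f^T\otimes\mathbf 1$ outside $S$. Here $f^T$ is spherical, and acts on a representation $\pi$ by the value of $T$ on the components $\pi_v\otimes\mu_w^{n-1}$.

Fix a level for $f_S$. The compactly supported functions of that level on $U(V)(F)\backslash U(V)(\mathbb A)$ are spanned by finitely many cusp forms and finitely many families of pseudo-Eisenstein series. Each family is a finite $\mathcal H$-module.

By §2.5, the eigenvalues in such a family are those of isobaric sums containing a summand $\sigma\boxplus\bar\sigma^\vee$. The $\Pi_i$ are distinct and conjugate self-dual, so $\Pi$ is not among them. Hence there is $T$ with $T(\Pi)=1$ such that, at our level, $f^T$ is the projector onto $\mathcal A_\Pi(V)$. After multiplying $T$ by the element of Proposition 7.1.1, we may suppose that it also has the property stated there.

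Put $f=f_S\otimes f^T$ and $\Phi=\Phi_S\otimes\mathbf 1$, and let $\phi$ be as in §8.2. The kernel of $f$ is a finite sum of products of cusp forms. So $g\mapsto\sum_\gamma f(g^{-1}\gamma g)$ has compact support on the automorphic quotient, and its integral is the trace in the statement.

On that support and for small $t$, Riemann–Roch gives $|t|^{2n}\sum_{\xi\in V}\Phi(tg^{-1}\xi)=\int\Phi$. The left side of the identity is therefore
$$|t|^{2n}\int_{U(V)(F)\backslash U(V)(\mathbb A)}\sum_{\gamma,\xi}f(g^{-1}\gamma g)\,\Phi(tg^{-1}\xi)\,dg.$$

This is $|t|^{2n}$ times a finite sum of regular orbital integrals. The functions still match at every place, since $t$ lies at a split place. The product of the $\omega_v$ is $1$ on rational points, and hermitian spaces satisfy the Hasse principle. So the expression equals $|t|^{2n}I(t)$.

By Theorem 6.1.1 and the holomorphy in Corollary 8.2.1, this is $\sum_{a+b=n}Z_{a,b}(1,1)$. Corollary 8.2.1 gives its value. $\square$

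**9.2. The multiplicities.** — Let $\Pi$ be a parameter. A function $f_v$ with regular semisimple support is a finite sum of functions $f_{v,j}$, for each of which there is $\Phi_{v,j}$ of integral $1$ such that $f_{v,j}\otimes\Phi_{v,j}$ has regular support.

Combine Theorems 9.1.1 and 5.1.1. The products over $S$ of the $c_{a,b}$ and of the $\varepsilon(V_v)$ are $1$. So for all $f_S$ with regular semisimple support,
$$\operatorname{tr}\big(f_S\mid\mathcal A_\Pi(V)^{K^S}\big)=\sum_{(\rho_v)_{v\in S}}\Big(2^{-r}\sum_I\ \prod_{i\notin I}\ \prod_{v\in S}\rho_v([\Pi_{i,v}])\Big)\prod_{v\in S}\operatorname{tr}\pi(\Pi_v,\rho_v)(f_v),$$
where $V_{\rho_v}\simeq V_v$. The bracket is $1$ if $\prod_{v\in S}\rho_v([\Pi_{i,v}])=1$ for all $i$, and $0$ otherwise.

To apply linear independence we need $\mathcal A_\Pi(V)^{K^S}$ to have finite length. Let $\pi$ be a constituent and $v\in S$. By local-global compatibility [GL], the semisimple local parameter of $\pi_v$, restricted to $E_v$, is that of $\Pi_v\otimes\mu_v^{1-n}$. This parameter agrees with the Fargues–Scholze parameter and is compatible with close fields [LH1, LH2]. Over $p$-adic fields it is the semisimplification of the parameter of [Mo, KMSW] ([Pe] for unramified $E_v/F_v$, [DHKZ] in general), and the same holds for linear groups. By [Oi], the depth of $\pi_v$ is then bounded in terms of $\Pi_v$. So all constituents have vectors fixed by a single compact open subgroup, and the length is finite.

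Since $p>p_0(n)$, linear independence of characters on the regular semisimple set now identifies $\mathcal A_\Pi(V)^{K^S}$ as a representation of $U(V)(F_S)$. Letting $S$ grow and using assertion 2 of Theorem 5.1.1, we obtain the formula for $\mathcal A_\Pi(V)$ in Theorem 1.4.1. In particular $\mathcal A_\Pi(V)\subset\mathcal A_{\rm temp}(V)$.

The same argument shows that $\mathcal A_\Pi(V)=0$ if $\Pi$ is as in §7.1 but is not a parameter.

**9.3. Exhaustion.** — Let $\pi\subset\mathcal A_{\rm temp}(V)$ be irreducible, and let $\Pi=\boxplus\Pi_i$ be given by §2.5. Since $\pi$ is tempered at almost all places, the $\Pi_i$ are unitary. It remains to see that they are distinct and conjugate self-dual. We use the standard argument with Eisenstein series.

Fix $i$, and add $n_i$ hyperbolic planes to $V$. Consider the representation induced from $\sigma|\cdot|^s\otimes\pi$, with $\sigma$ unitary cuspidal on $G_{n_i}$. We can choose $\sigma$, a twist of $\Pi_i$ or of $\Pi_i^\vee$ by a power of $\mu$, so that the unramified part of the intertwining operator is
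$$\frac{L^S(s,\Pi_i^\vee\times\Pi)\ L^S(2s,\sigma,\mathrm{As}^\pm)}{L^S(1+s,\Pi_i^\vee\times\Pi)\ L^S(1+2s,\sigma,\mathrm{As}^\pm)}.$$
At $s=1$ this has a pole whose order is the multiplicity of $\Pi_i$ in $\Pi$. The local operators at $S$ do not vanish identically there, as one sees on sections supported in the open cell.

The poles of the global operator in $\operatorname{Re}s>0$ are simple, and a real pole requires $\sigma\simeq\bar\sigma^\vee$ [MW, IV.3.11–12]. So $\Pi_i$ occurs once and is conjugate self-dual. Since $\mathcal A_\Pi(V)\ne0$, §9.2 shows that $\Pi$ is a parameter. The sum over $\Pi$ is direct by §2.5. This completes the proof of Theorem 1.4.1. $\square$

## References

[ABPS] A.-M. Aubert, P. Baum, R. Plymen, M. Solleveld, *The local Langlands correspondence for inner forms of $\mathrm{SL}_n$*, Res. Math. Sci. 3 (2016).

[AGIKMS] H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. Mínguez, S. W. Shin, *Local intertwining relations and co-tempered $A$-parameters of classical groups*, arXiv:2410.13504.

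[AR] *The unramified Arthur–Ramanujan conjecture*, arXiv:2612.29494.

[BCZ] R. Beuzart-Plessis, P.-H. Chaudouard, M. Zydor, *The global Gan–Gross–Prasad conjecture for unitary groups: the endoscopic case*, Publ. Math. IHÉS 135 (2022).

[BI] S. Bartling, K. Ito, *Close fields, affine Springer fibers and fundamental lemmas*, arXiv:2603.18574.

[BK] C. Bushnell, P. Kutzko, *Smooth representations of reductive $p$-adic groups: structure theory via types*, Proc. London Math. Soc. 77 (1998).

[BLZZ] R. Beuzart-Plessis, Y. Liu, W. Zhang, X. Zhu, *Isolation of the cuspidal spectrum, with applications to the Gan–Gross–Prasad conjecture*, Ann. of Math. 194 (2021).

[BP1] R. Beuzart-Plessis, *Plancherel formula for $\mathrm{GL}_n(F)\backslash\mathrm{GL}_n(E)$ and applications to the Ichino–Ikeda and formal degree conjectures for unitary groups*, Invent. Math. 225 (2021).

[BP2] R. Beuzart-Plessis, *La conjecture locale de Gross–Prasad pour les représentations tempérées des groupes unitaires*, Mém. Soc. Math. France 149 (2016).

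[CGH] R. Cluckers, J. Gordon, I. Halupczok, *Local integrability results in harmonic analysis on reductive groups in large positive characteristic*, Ann. Sci. ÉNS 47 (2014).

[CL] P.-H. Chaudouard, G. Laumon, *Le lemme fondamental pondéré. II. Énoncés cohomologiques*, Ann. of Math. 176 (2012).

[De] P. Deligne, *Les corps locaux de caractéristique $p$, limites de corps locaux de caractéristique $0$*, in Représentations des groupes réductifs sur un corps local, Hermann, 1984.

[DHKZ] P. Daniels, P. van Hoften, D. Kim, M. Zhang, *Igusa stacks and the cohomology of Shimura varieties II*, preprint.

[Fl1] Y. Flicker, *Twisted tensors and Euler products*, Bull. Soc. Math. France 116 (1988).

[Fl2] Y. Flicker, *On distinguished representations*, J. reine angew. Math. 418 (1991).

[Ga] R. Ganapathy, *A Hecke algebra isomorphism over close local fields*, Pacific J. Math. 319 (2022).

[GGP] W. T. Gan, B. Gross, D. Prasad, *Symplectic local root numbers, central critical $L$-values, and restriction problems in the representation theory of classical groups*, Astérisque 346 (2012).

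[GL] A. Genestier, V. Lafforgue, *Chtoucas restreints pour les groupes réductifs et paramétrisation de Langlands locale*, arXiv:1709.00978.

[GV] R. Ganapathy, S. Varma, *On the local Langlands correspondence for split classical groups over local function fields*, J. Inst. Math. Jussieu 16 (2017).

[HD] C. Halleck-Dubé, *The weighted fundamental lemma for non-split groups*, arXiv:2611.26750.

[JR] H. Jacquet, S. Rallis, *On the Gross–Prasad conjecture for unitary groups*, Clay Math. Proc. 13 (2011).

[JS] H. Jacquet, J. Shalika, *On Euler products and the classification of automorphic representations I*, Amer. J. Math. 103 (1981).

[JZ] H. Jacquet, D. Zagier, *Eisenstein series and the Selberg trace formula II*, Trans. Amer. Math. Soc. 300 (1987).

[Ka] D. Kazhdan, *Representations of groups over close local fields*, J. Analyse Math. 47 (1986).

[KMSW] T. Kaletha, A. Mínguez, S. W. Shin, P.-J. White, *Endoscopic classification of representations: inner forms of unitary groups*, arXiv:1409.3731.

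[Le] B. Lemaire, *Représentations génériques de $\mathrm{GL}_N$ et corps locaux proches*, J. Algebra 236 (2001).

[LH1] S. D. Li-Huerta, *Local-global compatibility over function fields*, arXiv:2301.09711.

[LH2] S. D. Li-Huerta, *On close fields and the local Langlands correspondence*, arXiv:2407.07063.

[Li] Y. Liu, *Relative trace formulae toward Bessel and Fourier–Jacobi periods of unitary groups*, arXiv:1012.4538; Manuscripta Math. 145 (2014).

[LL] L. Lafforgue, *Chtoucas de Drinfeld et correspondance de Langlands*, Invent. Math. 147 (2002).

[Lo] L. Lomelí, *Ramanujan conjecture and Riemann hypothesis for the unitary groups over function fields*, arXiv:2610.23985.

[Lu] W. Lu, *A relative trace formula approach to the stable trace formula on the unitary group*, thesis, MIT.

[LXZ] S. Leslie, J. Xiao, W. Zhang, *Unitary Friedberg–Jacquet periods and their twists: fundamental lemmas*, arXiv:2503.09500.

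[Mo] C. P. Mok, *Endoscopic classification of representations of quasi-split unitary groups*, Mem. Amer. Math. Soc. 235 (2015).

[MW] C. Mœglin, J.-L. Waldspurger, *Spectral decomposition and Eisenstein series*, Cambridge Univ. Press, 1995.

[Oi] M. Oi, *Depth preserving property of the local Langlands correspondence for non-quasi-split unitary groups*, arXiv:1807.08232, Theorems 1.2 and 1.3.

[Pe] H. Peng, *Fargues–Scholze correspondence and endoscopic classification for special orthogonal and unitary groups*, preprint.

[Ro] F. Rodier, *Modèle de Whittaker et caractères de représentations*, Lecture Notes in Math. 466 (1975).

[Se] V. Sécherre, *Supercuspidal representations of $\mathrm{GL}_n(F)$ distinguished by a Galois involution*, Algebra Number Theory 13 (2019).

[Sh] F. Shahidi, *Eisenstein series and automorphic $L$-functions*, Amer. Math. Soc., 2010.

[VL] V. Lafforgue, *Chtoucas pour les groupes réductifs et paramétrisation de Langlands globale*, J. Amer. Math. Soc. 31 (2018).

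[Wa1] J.-L. Waldspurger, *La formule de Plancherel pour les groupes $p$-adiques, d'après Harish-Chandra*, J. Inst. Math. Jussieu 2 (2003).

[Wa2] J.-L. Waldspurger, *Les facteurs de transfert pour les groupes classiques: un formulaire*, Manuscripta Math. 133 (2010).

[Xi] J. Xiao, *Endoscopic transfer for unitary Lie algebras*, arXiv:1802.07624.

[Yu] Z. Yun, *The fundamental lemma of Jacquet and Rallis*, with an appendix by J. Gordon, Duke Math. J. 156 (2011).
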